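\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}

\title{Leafwise symplectic foliations of five-manifolds\\
and of the seven-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
Mori, following Mitsumatsu, obtained a leafwise symplectic foliation from a
contact open book under strong conditions on the binding. We show that in
dimension five such a foliation exists with no condition on the binding.
Hence every almost contact structure on a closed $5$-manifold is homotopic to
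a smooth codimension one symplectic foliation. As an application, we construct
a smooth codimension one symplectic foliation of $S^7$.
\end{abstract}

\section{Introduction}
Mitsumatsu \cite{Mi} found a leafwise symplectic form on Lawson's foliation of
$S^5$. Mori \cite{Mo} turned this into an extension theorem for an open book
supporting a contact structure. He assumes that the binding has a cosymplectic
structure compatible with its contact form, and that the $2$-form of this
structure extends to a closed form on the page. He then obtains a symplectic
foliation to which the contact structure converges. A related criterion is given
in \cite{Mi2}. In both cases the binding must fiber over the circle. This excludes
all Milnor open books of $S^{2n+1}$ with $n\ge3$, whose bindings are simply connected.

The strongest existence results known to us are due to Gironella and Toussaint
\cite{GT}. They construct symplectic foliations on a large class of simply
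connected almost contact $5$-manifolds, including those with $b_2\ge2$.
In dimension at least $7$ they solve the existence problem for the weaker notion
of conformal symplectic foliation. They record as open the existence of
symplectic foliations in general, and on $S^{2n+1}$ for $n\ge3$ in particular.

In this article we settle the existence problem in dimension five and on $S^7$.
Everything rests on a filling result for $T^3\times D^2$
(Proposition~\ref{prop}). It allows us to drop all hypotheses on the binding.

\begin{theorem}[Theorem~\ref{thm}]
Let $\alpha$ be a contact form adapted to an arbitrary open book of a closed
connected $5$-manifold $M$. Then $M$ has a symplectic foliation which, outside a
neighborhood of the binding, consists of the pages with the form $d\alpha$.
Moreover every almost contact structure on $M$ is homotopic to a symplectic
foliation. Thus a closed oriented $5$-manifold admits a symplectic foliation if
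and only if $W_3=0$.
\end{theorem}

\begin{theorem}[Theorems~\ref{seven} and \ref{stable}]
The sphere $S^7$ admits a symplectic foliation. So does every connected sum of
copies of $S^3\times S^4$, and so does $M\#(S^2\times S^5)$ for every closed simply
connected almost contact $7$-manifold $M$.
\end{theorem}

One part of Mori's theorem is not generalized here. Our foliation is joined to
the contact structure through twisted contact structures, but we do not prove that
it is a limit of contact structures. The spheres of dimension at least $9$ also
remain open.

Several of our tools are borrowed. Symplectic turbulization goes back to \cite{Mi}
and was developed in \cite{OT}; see also \cite{GT}. The use of commutators to remove
holonomy is Thurston's \cite{Th2}. The corner in \S\ref{binding} is a version of
Eliashberg's cobordism \cite{El} (see \cite{DGZ} for higher dimensions), which was
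applied to symplectic foliations in \cite{GT}. Lefschetz fibrations over foliated
$3$-manifolds appear in \cite{Ve,KKMM}.

\section{Definitions and statement of result}
All objects are of class $C^\infty$, and $S^1=\R/\Z$. On $\C\ni w$ we use
$\rho=\pi|w|^2$ and the angle $\theta\in S^1$. We put $D_a=\{\rho\le a\}$.

\begin{definition}
A {\em symplectic foliation} of a $(2n+1)$-manifold is given by a $1$-form $\nu$
and a $2$-form $\omega$ with
\[
\nu\wedge d\nu=0,\qquad \nu\wedge d\omega=0,\qquad \nu\wedge\omega^n\neq0 .
\]
Only the cooriented foliation $\F=\ker\nu$ and the restriction of $\omega$ to its
leaves matter. The form $\nu\wedge\omega^n$ orients the manifold. We write $d_\F$
for the leafwise differential.
\end{definition}

If we keep only the last condition, we get an {\em almost contact structure}.
Equivalently, $(\nu,\omega-d\nu)$ is a twisted contact structure in the
terminology of \cite{Mo}.

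If $\F$ is transverse to the boundary, we call the restriction of $(\nu,\omega)$ to
the boundary its {\em boundary datum}. By the leafwise Moser argument, the datum and
the orientation determine the symplectic foliation on a collar \cite[\S2.2]{GT}.
Hence two symplectic foliations can be glued by any diffeomorphism of boundary
components which preserves the data and reverses the boundary orientations.

\begin{definition}
A datum on $T^4$ is {\em fillable} if, for every linear identification
$T^4\cong\partial(T^3\times D^2)$ and for both orientations of $T^3\times D^2$,
it is the boundary datum of a symplectic foliation of $T^3\times D^2$ inducing that
orientation.
\end{definition}

\begin{definition}
Let $z$ be the last coordinate of $T^4=T^3\times S^1$. A {\em toric datum} is a pair
\[
\nu=dz+\sum_{j=1}^m b_j(z)\mu_j,\qquad \tau=\tau(z)\qquad(m\ge0).
\]
Here $\mu_j\ne0$ is a constant integral $1$-form on $T^3$, and $\tau(z)$ is a constant
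$2$-form on $T^3$ for each $z$. The functions $b_j$ are supported in the interiors of
disjoint closed arcs $I_j\subset S^1$. We require that
\begin{itemize}
\item[(a)] $\mu_j\wedge\tau'(z)=0$ for $z\in I_j$, and
\item[(b)] $\ell\wedge\tau(z)$ is non-zero and independent of $z$ for some primitive
constant integral $1$-form $\ell$ which is proportional to no $\mu_j$.
\end{itemize}
\end{definition}
Such a form $\nu$ is integrable, and (a) makes $\tau$ leafwise closed.

\begin{proposition}\label{prop}
Every toric datum is fillable.
\end{proposition}

We use open books in the normal form of \cite[\S2]{Mo}. A contact form $\alpha$ is
{\em adapted} to an open book with binding $N$ and page angle $\theta$ if $d\alpha$ is
positively symplectic on the pages and
\begin{equation}\label{adapted}
\alpha=f(\rho)\eta+g(\rho)d\theta\quad\textrm{on}\quad N\times D_1 .
\end{equation}
Here $\eta$ is a contact form on $N$, and $f>0$, $f'\le0\le g'$, $fg'-f'g>0$. Moreover
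$(f,g)=(1,\rho)$ near $\rho=0$, and $g=1$ near $\rho=1$.

By Giroux's theorem \cite{Gi} (see also \cite{HH}), every cooriented contact structure
on a closed connected manifold has a form adapted to an open book with Weinstein pages.
The binding is then connected if the dimension is at least $5$. In dimension $3$ it can
be made connected by stabilization. We also use the fact that every almost contact
structure on a closed manifold is homotopic to a contact structure \cite{BEM}
(see \cite{CPP} for dimension five).

\begin{theorem}\label{thm}
Let $M$ be a closed connected oriented $5$-manifold.
\begin{itemize}
\item[(i)] Let $\alpha$ be a contact form adapted to an open book with binding $N$.
Then the pages with the form $d\alpha$ extend from the complement of $N\times D_1$ to
a symplectic foliation of $M$. If $N$ is connected, this foliation is homotopic to
$(\alpha,d\alpha)$ through almost contact structures.
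\item[(ii)] Every almost contact structure on $M$ is homotopic to a symplectic
foliation. In particular, $M$ has a symplectic foliation if and only if its third
integral Stiefel--Whitney class $W_3$ vanishes.
\end{itemize}
\end{theorem}

\section{Proof of Theorem~\ref{thm}}
\subsection{Proof of Proposition~\ref{prop}}

\begin{lemma}\label{const}
A pair of constant forms $(\nu,\tau)$ on $T^4$ with $\nu\wedge\tau\ne0$ is fillable.
\end{lemma}
\begin{proof}
Adding a multiple of $\nu$ to $\tau$, we may assume $\tau^2=0$. Take a constant $1$-form
$\ell$ with $\nu\wedge\ell\wedge\tau\neq0$. Take a nowhere vanishing pair $(p(r),q(r))$
which equals $(1,0)$ near $r=0$ and $(0,\pm1)$ for $r\ge1/2$. On $T^4\times[0,1]$ put
\[
\widetilde\nu=p\nu+q\,dr,\qquad \omega=\tau+(p\,dr-q\nu)\wedge\ell .
\]
Then $\widetilde\nu\wedge d\widetilde\nu=0$, $\widetilde\nu\wedge d\omega=0$, and
$\widetilde\nu\wedge\omega^2=2(p^2+q^2)\,\nu\wedge dr\wedge\ell\wedge\tau$.
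This symplectic foliation has the given datum at $r=0$. Near $r=1$ its leaves are the
tori $T^4\times\{r\}$ with a constant symplectic form. The sign of $\ell$ selects the
orientation, and the sign of $q(1)$ selects the coorientation of these tori.

The pair $(dx_3,\ dx_1\wedge dx_2\pm d\rho\wedge d\theta)$ on $T^3\times D^2$ has a
constant boundary datum, so we can attach a collar of the same kind to it. Identify the
two families of tori by the prescribed linear map. Choose the signs so that both the
orientations and the coorientations agree. Then the two constant symplectic forms orient
$T^4$ in the same way. Since $GL^+(4,\R)$ is connected, they are joined by a path of
constant symplectic forms. Inserting $T^4\times[0,1]$ with this path on its levels
completes the filling.
\end{proof}

The remaining steps take place on $T^2\times\Sigma\times S^1$. Here $T^2\ni(x,y)$, the
last coordinate is $z$, and $\Sigma$ is a compact surface with an area form $\sigma$.
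The foliations will be transverse to $\partial_z$, so projection identifies their tangent
spaces with those of $T^2\times\Sigma$. Suppose that a leafwise closed $2$-form $\Omega$
is non-degenerate on the $T^2$-directions. Then, as in \cite{Th3},
\begin{equation}\label{trick}
\Omega+C\sigma\quad\textrm{is leafwise symplectic for $|C|$ large.}
\end{equation}
The term $C\sigma$ does not affect the boundary data, and the sign of $C$ selects the
orientation. So it suffices to construct $\Omega$.

Given coordinates $(c,x,y)$ on $T^3$, we write
\begin{equation}\label{split}
\tau(z)=A(z)\,dx\wedge dy+dc\wedge\lambda(z),\qquad\lambda=\lambda_1dx+\lambda_2dy .
\end{equation}
We also regard $\lambda$ as an $\R^2$-valued function.

Let $\Pi$ be the annulus $S^1\times[0,1]$ with a small open disc removed. Denote its
boundary circles by $C_0=S^1\times\{0\}$, $C_1=S^1\times\{1\}$ and $C_2$, each with a
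coordinate $c$. Choose closed $1$-forms $\kappa$ and $\kappa'$ on $\Pi$ which are equal
near $(C_0,C_1,C_2)$ to
\[
\kappa=(dc,\ dc,\ 0),\qquad \kappa'=(0,\ dc,\ dc).
\]
Suppose that $T^2\times\Pi\times S^1$ has symplectic foliations of both orientations
with the same data, and that the data over $C_1$ and $C_2$ are fillable. {\em Then the
datum over $C_0$ is fillable.} Indeed, filling $C_2$ with $T^2\times D^2\times S^1$ turns
this manifold into a collar, and then we fill $C_1$ as prescribed.

\begin{lemma}\label{zero}
A toric datum with $m=0$ is fillable.
\end{lemma}
\begin{proof}
Choose coordinates with $\ell=dc$, so that $A\ne0$ is constant. Let $\bar\lambda$ be the
mean of $\lambda$. Since $\sqrt2$ is Diophantine, Fourier series give a smooth function
$h:S^1\to\R^2$ with
\[
h(z+\sqrt2)-h(z)=\lambda(z)-\bar\lambda .
\]
Foliate $\Pi\times S^1$ by $dz+\sqrt2\kappa'$. Take an arc with both ends on $C_0$ which
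separates $C_1$ from $C_2$. On a thin strip around it, $\sqrt2\kappa'=dk$, where $k=0$ at
one end and $k=\sqrt2$ at the other. Let $\delta$ be a closed $1$-form which is supported
in the strip and dual to the arc. Since $z+k$ is constant on the leaves over the strip,
the $\R^2$-valued form
\[
\Lambda=\bar\lambda\kappa+h(z+k)\,\delta
\]
is leafwise closed. For the right sign of $\delta$, its integral over $C_0\times\{z\}$ is
$\lambda(z)$. So it differs from $\lambda(z)dc$ over $C_0$ by a leafwise exact form.
Adding $d_\F$ of a function supported near $C_0\times S^1$, we arrange that
$\Lambda=\lambda(z)dc$ over $C_0$.

Pull the foliation back to $T^2\times\Pi\times S^1$ and put
$\Omega=A\,dx\wedge dy+\Lambda_1\wedge dx+\Lambda_2\wedge dy$. The datum over $C_0$ is the
given one. Those over $C_1$ and $C_2$ are constant, so Lemma~\ref{const} applies.
\end{proof}

\begin{lemma}\label{erase}
A toric datum is fillable if $\mu_j\wedge\tau(z)\ne0$ for all $j$ and all $z\in S^1$.
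\end{lemma}
\begin{proof}
We use induction on $m$, starting from Lemma~\ref{zero}. It suffices to construct a
symplectic foliation of $T^4\times[0,1]$, in both orientations, which joins the given datum
to one of the same kind without the term $b_1\mu_1$. Rescaling $b_1$, choose coordinates
with $\mu_1=dc$. In (\ref{split}) the function $A$ vanishes nowhere, and by (a) it is
constant on $I_1$. Let $J$ be the interior of $I_1$.

{\em The foliation.} The holonomy of $dz+b_1dc$ around the $c$-circle is a compactly
supported diffeomorphism of $J$. The group of such diffeomorphisms is perfect \cite{Th1},
so the holonomy is a product of, say, $e$ commutators. Let $\Sigma$ be the annulus
$S^1\times[0,1]$ with $e$ disjoint discs replaced by once-punctured tori $P_1,\dots,P_e$,
away from the arc $\gamma=\{0\}\times[0,1]$. Let $C_0$ and $C_1$ be its boundary circles.
Take a map $\pi:\Sigma\to S^1$ equal to $c$ near $C_0\cup\gamma\cup C_1$.

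Suspending the commutators gives a foliation of $\Sigma\times J$ transverse to
$\partial_z$. It is defined by $dz+b_1dc$ over $C_0$. It is defined by $dz$ over
$\gamma\cup C_1$ and outside $\Sigma\times J_0$, where $J_0\subset J$ is a compact interval.
The required trivialization over $C_0\cup\gamma\cup C_1$ extends over $\Sigma$ because the
group of diffeomorphisms supported in $J_0$ is contractible.

Choose simple closed curves $a_i,a_i'\subset P_i$ meeting transversely once. Choose a
closed $1$-form $\zeta$, supported in the interiors of the $P_i$, which is positive along
all these curves. Over a small interval in $J\setminus J_0$, replace $dz$ by
$dz+b(z)\zeta$ for a bump function $b$. Fix $z_1\neq z_2$ at which $b\neq0$. Then
\begin{equation}\label{curves}
a_i\times\{z_1\},\quad a_i'\times\{z_2\}\qquad(i=1,\dots,e)
\end{equation}
are disjoint closed transversals.

Pull this foliation back to $T^2\times\Sigma\times J$. Over the complement of $J$, define
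the foliation and $\Omega$ by pulling back $\nu$ and $\tau$ under the map
$T^2\times\Sigma\times S^1\to T^3\times S^1$ induced by $\pi$.

{\em The form over $J$.} Let $\widehat\lambda(z)$ be the integral of $\lambda\,dc$ along the
leaf of $dz+b_1dc$ in $[0,1]\times J$ which ends at $(1,z)$. It is an average of values of
$\lambda$ on $J$, and it equals $\lambda(z)$ near $\partial J$. Let $w$ be the leafwise
constant function near $\gamma\times J$ which equals $z$ on $\gamma\times J$. We choose a
multivalued function $G:\Sigma\times J\to\R^2$, single valued off $\gamma\times J$, whose
branches across $\gamma\times J$ differ by $\widehat\lambda(w)$. Regarding $c$ and $\pi$
as real valued off $\gamma$, we require that
\begin{itemize}
\item[(i)] over $C_0$, $G$ is the leafwise primitive of $\lambda\,dc$ vanishing at $c=0$,
\item[(ii)] $G=c\,\widehat\lambda(z)$ over $C_1$,
\item[(iii)] $G=\pi\lambda(z)$ for $z$ near $\partial J$, and
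\item[(iv)] $G=0$ near the curves (\ref{curves}).
\end{itemize}
These conditions are affine, and they are compatible where they overlap. So $G$ exists by a
partition of unity. The form $d_\F G$ is single valued and leafwise closed. Put
\[
\Omega=A\,dx\wedge dy+d_\F G_1\wedge dx+d_\F G_2\wedge dy .
\]
By (iii) this matches the earlier definition, and (\ref{trick}) applies.

The datum over $C_0$ is the given one. The datum over $C_1$ is
$(\nu-b_1\mu_1,\widehat\tau)$, where $\widehat\tau$ is obtained by replacing $\lambda$ with
$\widehat\lambda$ on $J$. Each $\widehat\tau(z)$ is an average of values of $\tau$, and each
$\mu_j\wedge\tau(z)$ has constant sign. Hence the new datum satisfies (a), (b) and the
hypothesis of the lemma.

{\em The topology.} Remove the product of $T^2$ with a thin tube, foliated by discs, around
each curve (\ref{curves}). By (iv) the new boundary data are constant. So Lemma~\ref{const}
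lets us perform any Dehn surgery on these curves. We use the framings given by the fibers
$P_i\times\{z\}$.

Such a surgery amounts to cutting along the fiber, attaching a $2$-handle along the curve on
both sides, and regluing along the compressed fiber, which is a disc. Thus $P_i\times S^1$
becomes the union of two copies of $P_i\times[0,1]$, each with $2$-handles attached along
$a_i$ on one side and along $a_i'$ on the other. Since $a_i$ and $a_i'$ meet once, each copy
is $D^2\times[0,1]$. So $P_i\times S^1$ is replaced by $D^2\times S^1$ with meridian
$\partial P_i$. Consequently $T^2\times\Sigma\times S^1$ becomes $T^4\times[0,1]$ relative
to its boundary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
Choose coordinates with $\ell=dc$, so that $A\ne0$ is constant. Write
$\mu_j=\mu_j^0+n_jdc$, where $\mu^0_j\neq0$ is a form on $T^2$. Condition (a) says that
$\lambda'$ is a multiple of $\mu_j^0$ on $I_j$. So there is a function $v:S^1\to\R$ with
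$\lambda'=v'\mu_j^0$ on $I_j$ for every $j$. Let $K$ be a large integer. On
$T^2\times\Pi\times S^1$ put
\begin{align*}
\widetilde\mu_j&=\mu_j^0+n_j\kappa+K\kappa',\qquad
\widetilde\nu=dz+\sum_jb_j(z)\widetilde\mu_j,\\
\Omega&=A\,dx\wedge dy+\kappa\wedge\bigl(\lambda(z)+Kv(z)\kappa'\bigr).
\end{align*}
The form $\widetilde\nu$ is integrable. Over $I_j$ we have
$d\Omega=v'\,dz\wedge\kappa\wedge\widetilde\mu_j$, so $\widetilde\nu\wedge d\Omega=0$.
Elsewhere $\widetilde\nu=dz$, and the same equation holds because $d\Omega$ is a multiple
of $dz$. Hence (\ref{trick}) applies.

The datum over $C_0$ is the given one. Over $C_1$ we get the toric datum with $1$-forms
$\mu_j+Kdc$ and $2$-form $\tau(z)$. Over $C_2$ we get the toric datum with $1$-forms
$\mu^0_j+Kdc$ and $2$-form $A\,dx\wedge dy$. For large $K$, both satisfy the hypothesis of
Lemma~\ref{erase}.
\end{proof}

\subsection{A foliation of $S^3$ and its cap}\label{cap}
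\begin{definition}
Let $S=(S^{2k-1},\omega_S)$ be a symplectically foliated sphere. For $k=1$ we take the
foliation by points and $\omega_S=0$. A {\em cap} of $S$ is a symplectic foliation of
$H=S^1\times B^{2k}$ with the following form on a collar
$S^1\times[0,\varepsilon)\times S^{2k-1}$ of $\partial H$. The foliation is pulled back
from $S$, and the leafwise form is $ds\wedge d\theta+\omega_S$. Here $\theta\in S^1$, and
$s$ is the inward coordinate.
\end{definition}
If $H$ is a cap, then $(D_1\times S)\cup H$ is a symplectically foliated $S^{2k+1}$.
Multiplying the forms by a positive constant takes caps to caps.

\begin{proposition}\label{G}
There is a symplectic foliation $(\G,\omega_\G)$ of $S^3$ with the following properties.
\begin{itemize}
\item[(i)] It has a cap.
\item[(ii)] Up to a constant factor, it is $(D_1\times S^1)\cup H_1$ for a cap $H_1$ of $S^1$.
\item[(iii)] We have $S^3=V_0\cup(T^2\times[0,1])\cup V_1$, where the middle part is foliated
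by its levels. Each $V_i$ is a solid torus whose interior contains a smaller concentric solid
torus with meridians transverse to $\G$.
\end{itemize}
\end{proposition}
\begin{proof}
We construct a symplectic foliation of $S^5=\{\rho_0+\rho_1+\rho_2=10\}\subset\C^3$.
Indices are taken modulo $3$, and we put $\tau_i=d\theta_{i+1}\wedge d\theta_{i+2}$.
The quotient of $S^5$ by $T^3$ is a triangle. Let $R$ be the collar $\{\min\rho_i\le1\}$ of
its boundary, with the three inner corners rounded off where the two small coordinates lie
in $[1,3/2)$. Let $\Gamma$ be the inner boundary of $R$. The part of $S^5$ which does not
lie over $R$ is $T^3\times D^2$.

We first choose a circle valued function $z$ on $R$. Fix a function $u$ with $u(\rho)=0$
for $\rho\le1$ and $u(\rho)=\rho-1$ for $\rho\ge3/2$. At the vertex $\rho_j=10$, write
$i=j+1$, $k=j-1$, and $R_j=R\cap\{\rho_i,\rho_k\le3\}$. On $R_j$, up to one additive
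constant, we require
\[
z=\begin{cases}
\rho_k-\rho_i&\textrm{along }\Gamma,\\
u(\rho_k)-u(\rho_i)&\textrm{where }\min(\rho_i,\rho_k)\le1/2
\textrm{ or }\max(\rho_i,\rho_k)\ge2 .
\end{cases}
\]
These requirements are compatible. Extend $z$ over each strip
$\{\rho_i\le1,\ \rho_{i\pm1}\ge2\}$ so that $(z,\rho_i)$ are coordinates there. Then $z$
parametrizes $\Gamma$. Along the $i$-th strip it increases from $R_{i-1}$ to $R_{i+1}$. Put
\[
\begin{array}{lll}
\nu=dz+d\theta_j,&\omega=d\rho_i\wedge d\theta_i+d\rho_k\wedge d\theta_k&\textrm{over }R_j,\\[2pt]
\nu=dz+b(z)d\theta_{i-1}+\widetilde b(z)d\theta_{i+1},\quad&
\omega=d\rho_i\wedge d\theta_i+\tau_i&\textrm{over the $i$-th strip.}
\end{array}
\]
The functions $b,\widetilde b\ge0$ have disjoint supports. We take $b=1$ on the overlap with
$R_{i-1}$ and $\widetilde b=1$ on the overlap with $R_{i+1}$. For $i=1,2$ each support is an
interval. For $i=0$ the supports form four intervals, belonging in turn to
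$b,\widetilde b,b,\widetilde b$.

Each line defines a symplectic foliation. On the overlap of $R_j$ with the $i$-th strip,
$\nu=d\rho_k+d\theta_j$, so $d\rho_k\wedge d\theta_k=\tau_i$ on the leaves. On its overlap
with the $k$-th strip, $\nu=-d\rho_i+d\theta_j$, so $d\rho_i\wedge d\theta_i=\tau_k$ on the
leaves. Thus the definitions agree.

We compute the datum on $T^3\times\Gamma$. Over the $i$-th strip its $2$-form is $\tau_i$.
Over $R_j$ we have $d\rho_k=t\,dz$ and $d\rho_i=(t-1)dz$ along $\Gamma$, for a function
$t(z)$. Since $dz=-d\theta_j$ on the leaves, the $2$-form is
\[
\tau=t\,\tau_i+(1-t)\tau_k .
\]
Now $d\theta_j\wedge\tau_i=d\theta_j\wedge\tau_k=0$, which gives (a). Condition (b) holds
with $\ell=d\theta_0+d\theta_1+d\theta_2$. So, after rescaling $z$ and $\nu$, the datum is
toric. By Proposition~\ref{prop} the symplectic foliation extends over $S^5$.

The region $\{\rho_0\le1/2\}$ is a product $D_{1/2}\times S^3$. The coordinates on the second
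factor are $\theta_1$, $\theta_2$, and successively $\rho_1$, $z$, $\rho_2$. There $\nu$ is
pulled back from $S^3$, and $\omega=d\rho_0\wedge d\theta_0+\omega_\G$. This defines
$(\G,\omega_\G)$, and $\{\rho_0\ge1/4\}\cong S^1\times B^4$ is a cap of it.

On $\{\rho_1\le1\}\subset S^3$ we have $\nu=d\theta_2$ and
$\omega_\G=d\rho_1\wedge d\theta_1$. So $\{\rho_1\ge1/2\}$ is a cap of $S^1$, which proves (ii).

For (iii), take $T^2\times[0,1]$ between the second and third of the four intervals. The
meridians of $V_0$ are the $\theta_1$-circles, and they are transverse to $\G$ inside the
second interval. The meridians of $V_1$ are the $\theta_2$-circles, and they are transverse
to $\G$ inside the third.
\end{proof}

\begin{remark}
No closed leaf of this foliation of $S^5$ meets $S^3=\{\rho_0=0\}$. Otherwise the
intersection would be a null-homologous symplectic surface in the leaf (compare \cite{FM}).
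So the torus leaves of $\G$ lie in non-compact leaves. This is why closed leaves and
fibrations alone do not suffice in Proposition~\ref{prop}.
\end{remark}

\subsection{Passing to the binding}\label{binding}
\begin{lemma}\label{attach}
Let $Z$ be a compact boundary face of a symplectic manifold $(U,\omega_U)$. Let
$\varphi:Z\to S^1$ be a fibration such that $\tau=\omega_U|_Z$ is symplectic on the fibers.
Extend $\varphi$ to a collar and define $Y$ by $\iota_Y\omega_U=d\varphi$. Assume that $Y$
points outward and is tangent to any adjacent face. If $S$ has a cap, then the product
symplectic foliation of $U\times S$ extends over $Z\times B^{2k}$, attached along
$Z\times S^{2k-1}$.
\end{lemma}
\begin{proof}
The flow of $Y$ preserves $\omega_U$ and $\varphi$. So it gives a collar on which
$\omega_U=\tau+ds\wedge d\varphi$ with $s\le0$. Let $(H,\omega_H)$ be the cap. Pull its
foliation back to the fiber product $Z\times_{S^1}H\cong Z\times B^{2k}$, and use the closed
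leafwise form $\tau+\omega_H$. The tangent space of a leaf is the orthogonal sum of the
tangent space of the fiber of $\varphi$ and the lift, along $\ker\tau$, of the tangent space
of a leaf of $H$. So the form is leafwise symplectic. Near the boundary it is
$\tau+ds\wedge d\varphi+\omega_S$ with $s\ge0$, as required.
\end{proof}
The field $Y$ is always transverse to $Z$, since $d\varphi\ne0$ on $\ker\tau$. So pointing
outward is only a condition on the sign of $\varphi$.

Let $N$ be a closed contact manifold. We say that a symplectically foliated manifold $X$ has
{\em boundary of type $(N,S)$} if it has a collar $(1-\varepsilon,1]\times N\times S^{2k-1}$
on which the foliation is pulled back from $S$ and the form is $d(t\eta_0)+\omega_S$. Here
$\eta_0$ is a contact form for $N$.

\begin{proposition}\label{step}
Suppose that $X$ has boundary of type $(N,S)$ with $\dim N\ge3$. Take a supporting open book
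of $N$ with binding $N'$, and let $Z$ be the exterior of $N'$. Multiply the form on $X$, and
hence $\omega_S$, by a sufficiently small positive constant. Then, for any cap $H$ of $S$,
the symplectic foliation extends to
\[
X'=X\cup_{Z\times S^{2k-1}}(Z\times B^{2k}).
\]
The boundary of $X'$ is of type $(N',S')$, where $S'=(D_1\times S)\cup H$.
\end{proposition}
\begin{proof}
Let $\eta$ be an adapted form on $N$, equal to $f\eta'+g\,d\theta$ on $N'\times D_1$ as in
(\ref{adapted}). After scaling, the graph of $\eta_0$ lies below that of $\eta$ in the
symplectization. Over $N'\times D_1$ put $(r_1,r_2)=(tf,tg)$. The symplectic form there is
\[
d(t\eta)=d(r_1\eta')+dr_2\wedge d\theta,
\]
and $(r_2,\theta)$ are area and angle coordinates on $\C$. The graph of $\eta$ is a curve in
the square $\{r_1\le1,\ r_2\le1\}$. It starts along the side $r_1=1$ and ends along the side
$r_2=1$.

Let $U$ be the region of the symplectization above the graph of $\eta_0$ which is bounded by
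these two sides over $N'\times D_1$, and by the graph of $\eta$ elsewhere. Attach $U\times S$
to $X$. The outer boundary of $U$ has two faces. One is $\{r_1=1\}=N'\times D_1$. The other
is a copy of $Z$, with symplectic fibers for $\theta$.

Apply Lemma~\ref{attach} to $Z$ with $\varphi=\theta$. The field $Y$ points outward because
$d\theta$ is positive on the Reeb field. Near the corner $Y=\partial/\partial r_2$, which is
tangent to the other face.

The new boundary is $(N'\times D_1\times S^{2k-1})\cup(N'\times H)=N'\times S'$. Near both
parts, the foliation is pulled back from $S'$ and the form is $d(r_1\eta')+\omega_{S'}$
with $r_1\le1$.
\end{proof}
Since $N\times B^{2k}=(Z\times B^{2k})\cup(N'\times D^2\times B^{2k})$, we have
\begin{equation}\label{hole}
X\cup(N\times B^{2k})\cong X'\cup(N'\times B^{2k+2}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm}]
Let $X$ be the complement of the interior of $N\times D_{1-\varepsilon}$, foliated by the
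pages with the form $d\alpha$. By (\ref{adapted}), its boundary is of type $(N,S^1)$.

Choose a supporting open book of each component of the contact $3$-manifold $N$. Apply
Proposition~\ref{step} with the cap $H_1$ of Proposition~\ref{G}(ii). Since $\omega_{S^1}=0$,
the scaling imposes no restriction on $H_1$. We obtain $X'$ with boundary of type $(B,S')$.
Here $B$ is a union of circles, and $S'$ is $(\G,\omega_\G)$ up to a constant factor. By
(\ref{hole}), $M=X'\cup(B\times B^4)$.

Near each boundary component of $X'$ the form is $ds\wedge d\varphi+\omega_{S'}$, where
$\varphi$ is an angle on the circle and $s$ increases outward. So we can fill each copy of
$S^1\times B^4$ with the cap of Proposition~\ref{G}(i). Undoing the scaling gives the
foliation in (i).

Almost contact structures on $M$ are sections of a bundle with fiber
$SO(5)/U(2)\cong\C P^3$. This fiber has $\pi_2=\Z$ and $\pi_1=\pi_3=\pi_4=\pi_5=0$. So two
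sections are homotopic exactly when their difference class in $H^2(M;\Z)$ vanishes. Over $X$,
the pairs $((1-t)d\theta+t\alpha,\ d\alpha)$ join the foliation to the contact structure.
Hence the difference class comes from $H^2(M,X)\cong H_3(N)$. If $N$ is connected, it is a
multiple of the Poincar\'e dual of $[N]$. This is zero because $N$ bounds a page. This proves (i).

The first assertion of (ii) follows from (i) and the theorems of \cite{BEM} and \cite{Gi}
recalled in \S2. Finally, $W_3$ is the primary obstruction to a section of the above bundle,
and there are no higher ones.
\end{proof}

\section{Application}
We now foliate $S^7$. The idea is to kill the homology of a symplectic $4$-manifold by
surgeries along Lagrangian spheres. No single symplectic form can achieve this, because its
class vanishes on these spheres but not on the manifold. The torus leaves of $\G$ allow us
to use two different forms.

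\subsection{A four-manifold with two Lagrangian spheres}
We use the standard model of a Lefschetz singularity \cite[\S1.2]{Se}. Let $L$ be a Lagrangian
sphere in the interior of a compact symplectic manifold $(X,\omega)$ of dimension $2$ or $4$.
Then there are a Lefschetz fibration $E(X,\omega,L)\to D$ over a disc and a closed $2$-form
$\Omega$ on it with the following properties.
\begin{itemize}
\item[(i)] There is one critical point, lying over $0$. Near it the projection is holomorphic
and $\Omega$ is K\"ahler. Elsewhere $\Omega$ is symplectic on the fibers.
\item[(ii)] The fibration is the product $X\times D$, with $\Omega=\omega$, near
$\partial X\times D$ and over a neighborhood of an arc $I\subset\partial D$.
\item[(iii)] Over a radius ending on $I$ lies a disc, the thimble, which has boundary $L$ and
on which $\Omega$ vanishes. The total space is $X\times D$ with a handle attached along $L$.
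\end{itemize}
The construction in \cite{Se} takes place in a cotangent neighborhood of $L$, so it does not
need $\omega$ to be exact. The product structure near $I$ is obtained by pulling back under a
self-map of $D$ which collapses a neighborhood of $I$ to a point.

Adding a large multiple of a positive area form of the base to $\Omega$ gives a symplectic
form. Near the critical point the sum is K\"ahler, and elsewhere we argue as in (\ref{trick}).

\begin{lemma}\label{F}
There are a compact simply connected $4$-manifold $F$, built from handles of index at most $2$,
and a path $\omega_t$ $(0\le t\le1)$ of symplectic forms on it such that
\begin{itemize}
\item[(i)] $\omega_t$ is independent of $t$ near $\partial F$, and $\partial F$ fibers over
$S^1$ with symplectic fibers, and
\item[(ii)] $H_2(F;\Z)$ has a basis $[L_0],[L_1]$, where $L_i$ is a Lagrangian sphere for
$\omega_i$.
\end{itemize}
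\end{lemma}
\begin{proof}
On $(T^2,dx\wedge dy)$ consider the circles $a=\{y=0\}$ and $a'=\{x=0\}$. Start with the
product of $T^2$ and the square $[0,1]\times[-1,1]\ni(u,v)$. Attach a copy of
$E(T^2,dx\wedge dy,a)$, along its arc $I$, at the middle of each of the sides $u=0$ and $u=1$.
Attach a copy of $E(T^2,dx\wedge dy,a')$ on the side $v=1$, where $u<1/3$. This gives a
Lefschetz fibration of a manifold $F$ over a disc. It carries a closed form $\Omega_0$ equal
to $dx\wedge dy$ over the square. Up to homotopy, $F$ is $T^2$ with $2$-cells attached along
$a$, $a$ and $a'$. In particular it is simply connected.

Let $\chi(u)$ be $0$ for $u\le1/3$ and $1$ for $u\ge2/3$. The closed form $dx\wedge d\chi$
extends by zero to $F$, and it vanishes on the fibers. The monodromy of $\partial F$ is conjugate
to a product of two Dehn twists along $a$ and one along $a'$, so it has trace $0$. Hence a class
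in $H^2(\partial F;\R)$ is determined by its value on the fiber. Therefore $dx\wedge d\chi=d\xi$
on a collar of $\partial F$. Let $\psi$ be a function on the base which is supported in a thin
collar and equals $1$ near the boundary. Put
\[
\omega_t=\Omega_0+t\bigl(dx\wedge d\chi-d(\psi\xi)\bigr)+C\sigma,
\]
where $\sigma$ is an area form of the base. The middle term vanishes on the fibers, near the
critical points, and near $\partial F$. So for large $C$ these forms are symplectic and satisfy (i).

For $t=0,1$, let $L_t$ be the union of the two thimbles of $a$ and the cylinder
$\{v=0,\ y=-t\chi(u)\}$. It lies over an arc, which we may assume misses the support of $\psi$.
Thus $\sigma$ vanishes on it, and on the cylinder $\omega_t=dx\wedge d(y+t\chi)=0$. So $L_t$ is a
Lagrangian sphere for $\omega_t$. The group $H_2(F)$ has the basis $[L_0],[T^2]$, and
$[L_1]-[L_0]=\pm[T^2]$ for suitable orientations. This proves (ii).
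\end{proof}

\subsection{A leafwise symplectic foliation of $S^7$}
\begin{theorem}\label{seven}
The standard sphere $S^7$ admits a symplectic foliation. So does the connected sum of any
number of copies of $S^3\times S^4$.
\end{theorem}
\begin{proof}
Put $E_i=E(F,\omega_i,L_i)$ for $i=0,1$, and let $\Omega_i$ be its closed form. Let $D'$ be
another disc. Attach two copies of $D\times D'$ to a $4$-ball, along $I\times D'$ and two
disjoint $3$-balls in the boundary. The result is again a $4$-ball $B^4$. Over it we form
\[
W=(F\times\textrm{ball})\cup(E_0\times D')\cup(E_1\times D')\longrightarrow B^4,
\]
using the product structures over $I$. We smooth corners as usual.

The manifold $W$ is $F\times B^4$ with $3$-handles attached along $L_0$ and $L_1$. By
Lemma~\ref{F} it is contractible. Its handles have index at most $3$, so $\partial W$ is simply
connected. By Smale's theorem \cite{Sm}, $W\cong B^8$. Hence
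\[
S^7\cong\partial W=M_1\cup(\partial F\times B^4),
\]
where $M_1$ is the part of $W$ over $S^3=\partial B^4$.

The critical values of $M_1\to S^3$ are the two circles $K_i=\{0\}\times\partial D'$. They are
unknots in two disjoint $3$-balls, outside which $M_1$ is a product. The transverse meridians of
Proposition~\ref{G}(iii) are also unknots in $3$-balls, one inside each $V_i$. After an isotopy
of $S^3$, we may therefore assume that the $i$-th ball lies in the interior of $V_i$ and that
$K_i$ is transverse to $\G$. Along $K_i$, the projection from the leaves of $\G$ to $D$ is then
a local diffeomorphism. Since the unknot is reversible, we may assume that it preserves orientation.

The map $M_1\to S^3$ is transverse to $\G$. Let $\F$ be the pull-back of $\G$. Define a $2$-form
$\Omega$ on $M_1$ as follows.
\begin{itemize}
\item[(i)] Over the $i$-th ball it is $\Omega_i$, and over the rest of $V_i$ it is $\omega_i$.
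\item[(ii)] Over the level $T^2\times\{r\}$ of the middle part it is $\omega_{t(r)}$, where
$t(r)=0$ near $r=0$ and $t(r)=1$ near $r=1$.
\end{itemize}
The levels in (ii) are leaves of $\G$, so $\Omega$ is leafwise closed.

We claim that $\Omega+C\omega_\G$ is leafwise symplectic for large $C>0$. Near a critical circle,
each leaf projects diffeomorphically to a neighborhood of the critical point of $E_i$. There
$\Omega$ is K\"ahler, and $\omega_\G$ is the pull-back of a positive area form under a holomorphic
map. So the sum is K\"ahler for all $C\ge0$. Outside a fixed neighborhood of the critical circles,
the leaves of $\F$ submerse onto those of $\G$, and $\Omega$ is symplectic on the fibers. The
claim follows by compactness, as in (\ref{trick}).

Near $\partial M_1=\partial F\times S^3$, this symplectic foliation is the product of a collar in
$(F,\omega_0)$ with $(S^3,\G,C\omega_\G)$. The latter has a cap by Proposition~\ref{G}(i). By
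Lemmas~\ref{F}(i) and \ref{attach}, the symplectic foliation extends over $\partial F\times B^4$.
This foliates $S^7$.

For the second assertion, attach $m$ further copies of $E_0\times D'$. Place their critical values
on further transverse meridians of $V_0$, inside disjoint balls. The construction of the foliation
is unchanged. Now $W$ and $\partial W$ are simply connected, and the only reduced homology of $W$
is $H_3(W)=\Z^m$. By \cite{Sm}, $W$ is $B^8$ with $m$ handles of index $3$. Links of $2$-spheres in
$S^7$ are trivial and $\pi_2(SO(5))=0$. Hence $\partial W\cong\#_m(S^3\times S^4)$.
\end{proof}

\subsection{Towards higher dimensions}
Proposition~\ref{step} can be applied once more.

\begin{theorem}\label{stable}
Let $M$ be a closed connected almost contact $7$-manifold. Then some manifold obtained from $M$ by
surgery on one circle admits a symplectic foliation. If $M$ is simply connected, then
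$M\#(S^2\times S^5)$ admits a symplectic foliation.
\end{theorem}
\begin{proof}
Choose a contact structure on $M$. Choose supporting open books of $M$, of its binding $N^5$, and
of the binding $N^3$ of $N^5$, all with connected bindings. The last binding is a circle $B$.
Start with the pages of $M$, and apply Proposition~\ref{step} first with $H_1$ and then with the
cap of $\G$. By (\ref{hole}) we get a symplectic foliation of the exterior of $B$ in $M$. Its
boundary is of type $(B,S)$ for a symplectically foliated $5$-sphere $S$. Attaching the product
$D^2\times S$ gives a closed foliated manifold $M'$, obtained from $M$ by surgery on $B$.

If $M$ is simply connected, then $M'$ is the connected sum of $M$ with one of the two
$S^5$-bundles over $S^2$. If $M$ is not spin, these two sums are diffeomorphic. Suppose that $M$
is spin. For the non-trivial bundle, $w_2(M')$ would be dual to $\{0\}\times S$. But a page of
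$N^3$, closed up by $D^2\times\{*\}$, is an oriented surface with trivial normal bundle which meets
$\{0\}\times S$ once. Since $w_2(M')$ vanishes on this surface, the bundle is trivial.
\end{proof}

If the foliated $5$-spheres $S$ in this proof had caps, the surgery would be unnecessary, and every
closed almost contact $7$-manifold would carry a symplectic foliation. Our cap of $\G$ uses the
torus symmetry of $\G$, which the fillings of Proposition~\ref{prop} destroy. We do not know whether
these further caps exist. Nor do we know whether the foliation of Theorem~\ref{thm} can always be
chosen as a limit of contact structures isotopic to $\ker\alpha$, as it can under the hypotheses
of \cite{Mo}.

\end{document}
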